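# Hoare's Find with a Moving Pivot: Deterministic Selection with 2n + 2k Comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic variant of Hoare's find that selects the $k$-th smallest of $n$ elements with at most $2n+2k-4$ comparisons, on every input and for all $n$ and $k$. It finds the median with at most $3n-3$ comparisons. The algorithm changes its pivot while it partitions. It uses no recursion and no sampling, it runs in linear time, and its analysis fits on one page.

For the median, this matches the leading term of the $3n+o(n)$ bound that Schönhage, Paterson, and Pippenger obtained by mass production of partial orders. For other ranks, it improves the best known bounds. Combining the method with tournaments, we beat the bounds of Dor and Zwick for selecting the $\alpha n$-th element for every fixed $0<\alpha\le 0.47$. At $\alpha=1/3$, the count drops from about $2.95n$ to $8n/3$.

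Finally, we determine the smoothed complexity of deterministic selection under additive noise of magnitude $d\in\omega(\log n/n)$. It is $n+\min(k,n-k)\pm o(n)$, as in the average case.

## 1 Introduction

Hoare's find [16] selects the $k$-th smallest element of a sequence by comparing all elements to a pivot and continuing on the side that contains the target. With a random pivot, it needs a linear number of comparisons in expectation. With the usual deterministic pivot rules, it needs a quadratic number in the worst case.

Fouz, Kufleitner, Manthey, and Zeini Jahromi [14] studied whether noise in the input can replace the randomness of the algorithm, in the sense of smoothed analysis [18]. Their results show that it does so only in part. Even noise of constant magnitude leaves $\Theta(n^{3/2})$ comparisons, and the median-of-three rule does not lower this order. This leaves open whether some other simple deterministic rule makes find efficient.

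Deterministic linear-time selection has been known since 1973 [3], but it comes at a price. The median-of-medians algorithm runs a second recursion just to obtain a pivot. The algorithms with the fewest comparisons [9, 10, 17] manufacture large partial orders in intricate "factories".

We show that neither device is needed to reach $3n$ comparisons. We keep a sorted list of pivots and a cursor into that list. Each element is compared to the pivots next to the cursor, and the outcome moves the cursor. An element that falls between the two pivots becomes a pivot itself. The rule for moving the cursor forces every pivot to collect smaller and larger elements in a fixed ratio. As a result, every pivot pays for its comparisons, whichever side of the target it lies on.

### 1.1 Preliminaries

The input consists of $n$ distinct elements, which are accessed only through comparisons. Ties can be broken by position. The *target* is the $k$-th smallest element. We write $V_k(n)$ for the least number of comparisons with which a deterministic algorithm finds it in the worst case. Reversing the order gives $V_k(n)=V_{n+1-k}(n)$, so it suffices to consider $k\le (n+1)/2$. Logarithms are to base 2.

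**Perturbation Model: Additive Noise.** As in [14], an adversary chooses $s\in[0,1]^n$. The algorithm receives $\bar s_i=s_i+\nu_i$, where the $\nu_i$ are independent and uniform in $[0,d]$. The smoothed number of comparisons is the maximum over $s$ of the expected number of comparisons on $\bar s$. This model is used only in Section 4. All other bounds hold for every input.

### 1.2 Known Results

Blum, Floyd, Pratt, Rivest, and Tarjan [3] proved $V_k(n)\le 5.4305n$. Simpler or more practical versions of their algorithm are given in [1, 4]. Schönhage, Paterson, and Pippenger [17] reduced the bound to $3n+o(n)$. Dor and Zwick [10] reduced it to $2.95n+o(n)$, and their sharpest constant is slightly above $2.94$. For $k=\alpha n$ and every fixed integer $\ell\ge0$, Dor and Zwick [9] also proved

$$V_k(n)\le \Bigl(1+(\ell+2)\alpha+\frac{(\ell+2)(1-\alpha)}{2^{\ell}}\Bigr)\,n+o(n). \tag{1}$$

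This is below $3n$ for $\alpha<1/3$ and a suitable $\ell$. To our knowledge, these are still the best upper bounds for fixed $\alpha$. Dumitrescu [12] tabulates them, and Cremer [7] gives recent exact values for small $n$.

Bent and John [2] proved a lower bound of $(1+H(\alpha))n-o(n)$, where $H$ is the binary entropy function. For the median, this was raised to $(2+\varepsilon)n$ for a small $\varepsilon>0$ [11].

With randomization, $n+\min(k,n-k)+o(n)$ expected comparisons suffice [13]. Cunto and Munro [8] showed that $n+\min(k,n-k)-o(n)$ are necessary on average over a random permutation. Under additive noise with $d\ge 1/n$, Hoare's find with the first element as pivot needs $\Theta\bigl(\frac{n}{d+1}\sqrt{n/d}+n\bigr)$ comparisons for the worst $k$. The lower bound also holds for median-of-three [14].

### 1.3 New Results

Our main result is $V_k(n)\le 2n+2k-4$ (Section 2). The bound has no hidden lower-order term, and it holds under every perturbation model because it holds for every input. A variant finds weighted medians with $3n-3$ comparisons.

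In Section 3, we apply the cursor rule to tournaments instead of single elements. This lowers the constant in (1) by $(1-\alpha)/2^{\ell}$ for every $\ell\ge1$. Since $2+2\alpha\le 2.94$ for $\alpha\le0.47$, we improve the best known bound for every fixed $\alpha\in(0,0.47]$, and symmetrically for $\alpha\in[0.53,1)$. Table 1 gives some values. We do not improve the leading constant for the median itself, where the algorithm of Dor and Zwick remains asymptotically better.

| $\alpha$ | 0.05 | 0.1 | 0.2 | 0.25 | 1/3 | 0.4 | 0.45 | 0.5 |
|---|---|---|---|---|---|---|---|---|
| lower bound [2] | 1.286 | 1.469 | 1.722 | 1.811 | 1.918 | 1.971 | 1.993 | 2 |
| upper bound [9, 10] | 1.517 | 1.897 | 2.5 | 2.719 | 2.95 | 2.95 | 2.95 | **2.95** |
| this paper | **1.504** | **1.869** | **2.4** | **2.5** | **2.667** | **2.8** | **2.9** | 3 |

*Table 1: Worst-case comparisons per element for selecting the $\alpha n$-th smallest element.*

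Section 4 returns to additive noise. There, a different deterministic algorithm attains the average-case optimum as soon as $d\in\omega(\log n/n)$.

Several ingredients come from earlier work. Schönhage, Paterson, and Pippenger [17] keep a sorted list of elements with known smaller and larger elements attached. They discard from its ends and recycle the undecided elements, and so do we. The use of tournaments for small ranks follows [9]. What is new is the cursor rule, which creates the pivots and balances them without any factory. Section 4 combines the sampling algorithm of [13] with standard tools [5, 6]. The idea of taking random bits from comparison outcomes also appears in [15].

## 2 Find with a Moving Pivot: General Bound

**Theorem 2.1.** *For all $1\le k\le n$, the algorithm below finds the $k$-th smallest of $n$ elements in time $O(n)$ with at most $2n+2k-4$ comparisons. In particular, $V_k(n)\le 3n-3$ for all $k$.*

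The second statement follows from the first by symmetry. We describe the algorithm, prove that it is correct, and then count its comparisons.

### 2.1 The Algorithm

The algorithm repeatedly deletes elements that are known not to be the target. The remaining elements are *live*, and $r$ denotes the rank of the target among them. Every live element is in exactly one of three places:

- the *pool*, about which nothing is assumed;
- the sorted list of *pivots* $v_1<\dots<v_m$;
- a *bag*. Each pivot $v$ has a bag $L(v)$ of elements smaller than $v$ and a bag $H(v)$ of elements larger than $v$.

A *cursor* points to one of the $m+1$ gaps of the list. Initially, all elements are in the pool, the list is empty, and $r=k$. The algorithm repeats whichever of the following two steps applies.

**Placement (the pool is not empty).** Take any element $x$ from the pool. Let $p$ and $q$ be the pivots immediately to the left and to the right of the cursor. If one of them does not exist, the test involving it is skipped.

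- **(P1)** If $x>q$, add $x$ to $H(q)$. If $|H(q)|$ is now even, move the cursor to the right across $q$.
- **(P2)** Otherwise, if $x<p$, add $x$ to $L(p)$ and move the cursor to the left across $p$.
- **(P3)** Otherwise, insert $x$ into the gap as a new pivot with empty bags, and put the cursor immediately to the left of $x$.

**Removal (the pool is empty).** Let $\lambda=\sum_{i=1}^m|L(v_i)|$.

- **(R1)** If $r<\lambda+m$, delete $v_m$ and $H(v_m)$, and return $L(v_m)$ to the pool.
- **(R2)** Otherwise, if $r>\lambda+1$, delete $v_1$ and $L(v_1)$, decrease $r$ by $|L(v_1)|+1$, and return $H(v_1)$ to the pool.
- **(R3)** Otherwise, output $v_1$ and stop.

When a pivot is deleted, the two gaps next to it merge. The cursor stays on the same side of every other pivot.

### 2.2 Correctness

**Lemma 2.2.** *The algorithm terminates and outputs the target. Step (R1) deletes only elements larger than the target, and step (R2) deletes only elements smaller than the target.*

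*Proof.* Placements keep the list sorted and put elements only into bags to which they belong. Consider a removal, and assume inductively that the target is live and has rank $r$. The pool is empty, so $m\ge1$.

All pivots and all elements of the $L$-bags are at most $v_m$. Only elements of the $L$-bags can be smaller than $v_1$. Hence the ranks among the live elements satisfy

$$\operatorname{rank}(v_m)\ge\lambda+m \qquad\text{and}\qquad \operatorname{rank}(v_1)\le\lambda+1. \tag{2}$$

In case (R1), $v_m$ is therefore larger than the target, and so is all of $H(v_m)$. In case (R2), $v_1$ is smaller than the target, and so is all of $L(v_1)$. In both cases, $r$ remains correct. In case (R3), we have $\lambda+m\le r\le\lambda+1$. This forces $m=1$, and (2) gives $\operatorname{rank}(v_1)=\lambda+1=r$.

Every placement shrinks the pool, and every removal deletes an element or stops. Thus, the algorithm terminates. ∎

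### 2.3 Counting the Comparisons

The analysis rests on the following invariant.

**Lemma 2.3.** *At all times, every pivot $v$ satisfies $2|L(v)|\le|H(v)|\le2|L(v)|+2$.*

*Proof.* Write $a=|L(v)|$ and $b=|H(v)|$. We show that $b\in\{2a,2a+1\}$ while $v$ is to the right of the cursor, and that $b=2a+2$ while $v$ is to the left of it.

A new pivot is to the right of the cursor and has $a=b=0$. While $v$ is to the right, only $H(v)$ can grow, and the cursor crosses $v$ exactly when $b$ reaches $2a+2$. While $v$ is to the left, only $L(v)$ can grow. The first addition restores $b=2a$ and makes the cursor cross back. No other event changes the bags of $v$ or its side of the cursor. ∎

*Proof of Theorem 2.1.* Removals make no comparisons. We charge each placement to one pivot:

- (P1) makes one comparison, charged to $q$.
- (P2) makes at most two, charged to $p$.
- (P3) makes at most two, charged to the new pivot.

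A pivot whose bags finally have sizes $|L(v)|=a$ and $|H(v)|=b$ is thus charged at most $2+b+2a$. Every pivot is eventually deleted or output, so there are three cases.

1. The pivot is deleted by (R1). Then $b+1$ elements larger than the target are deleted. Since $2a\le b$, the charge is at most $2(b+1)$.
2. The pivot is deleted by (R2). Then $a+1$ elements smaller than the target are deleted. Since $b\le 2a+2$, the charge is at most $4(a+1)$.
3. The pivot is the target. Then its bags contain all other live elements, and the charge is at most $2+2b+4a$.

Each of the $n-k$ larger elements therefore accounts for at most 2 comparisons. Each of the $k-1$ smaller elements accounts for at most 4, and the target accounts for 2. The very first pivot is created without any comparison, which saves 2. The total is at most

$$2(n-k)+4(k-1)=2n+2k-4.$$

If we store the pool, the pivots, and the bags as linked lists and maintain their sizes and $\lambda$, then every step takes constant time. There are at most $n$ removals. Every placement makes a comparison or creates a pivot, and no element becomes a pivot twice. Hence the running time is $O(n)$. ∎

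The count does not depend on how the algorithm decides which end of the list to delete. It therefore extends to weighted selection. Here, the elements have positive weights $w(x)$, and we are given a positive number $W$ that is at most the total weight. The target is the smallest $x$ with $\sum_{y\le x}w(y)\ge W$.

**Corollary 2.4.** *Weighted selection needs at most $3n-3$ comparisons between elements and $O(n)$ other operations.*

*Proof.* Let $\Lambda$ be the total weight of the $L$-bags. Apply (R1) if $\Lambda+\sum_{i<m}w(v_i)\ge W$. Otherwise, apply (R2) if $\Lambda+w(v_1)<W$, and subtract the deleted weight from $W$. As in Lemma 2.2, these deletions are correct. If neither test succeeds, then $m=1$ and $v_1$ is the target.

In (P1), move the cursor every time. The proof of Lemma 2.3 then gives $a\le b\le a+1$. The charge $2+b+2a$ is thus at most $3(b+1)$ and also at most $3(a+1)$. Every element other than the target accounts for at most 3 comparisons. The 2 comparisons of the target are again saved at the first pivot. ∎

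## 3 Find with a Moving Pivot: Small Quantiles

If $k$ is small, most elements are larger than the target. It then pays to delete them in groups.

**Theorem 3.1.** *For every fixed integer $\ell\ge1$ and all $1\le k\le n$,*

$$V_k(n)\le n+(\ell+2)k+\frac{(\ell+1)(n-k)}{2^{\ell}}+O\Bigl(\frac n{\log n}\Bigr).$$

For $k=\alpha n$, the constant is that of (1) minus $(1-\alpha)/2^{\ell}$. For $\ell=1$, it is $2+2\alpha$. Throughout this section, let $h=\ell-1$ and $g=2^h$. Constants in the $O$-notation may depend on $\ell$.

### 3.1 Placing Tournaments

A *tournament of order 0* is a single element, which is its own *root*. Two tournaments of order $i$ are *joined* into one of order $i+1$ by comparing their roots. The smaller root becomes the new root, and the comparison is called an *edge*. A tournament of order $h$ is *full*. It has $g$ elements and $g-1$ edges, and its root is its minimum. Taking away that root *cuts* $h$ edges and leaves tournaments of orders $0,\dots,h-1$.

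The pool now holds tournaments. Whenever two of them have the same order $i<h$, we join them. As long as the pool contains a full tournament, we place it by applying the tests of Section 2.1 to its root $x$, with the following effects.

- In (P1), the whole tournament is added to $H(q)$. From now on, $|H(q)|$ counts tournaments.
- In (P2), only $x$ is added to $L(p)$. The $h$ remaining tournaments return to the pool.
- In (P3), $x$ becomes a pivot and keeps its tournament $T(x)$, which is not counted in $H(x)$.

The cursor moves as before, so Lemma 2.3 still holds.

If the pool contains no full tournament, then it contains fewer than $g$ elements. If the list is empty at this point, we sort these elements and stop. Otherwise, we perform a removal. Step (R1) now also deletes $T(v_m)$. Step (R2) returns to the pool the tournaments in $H(v_1)$ and the $h$ tournaments that remain of $T(v_1)$. Since the pool need not be empty, the tests have to be justified again.

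If $m>g$, we use them unchanged. We have $\operatorname{rank}(v_m)\ge\lambda+m$, so (R1) is correct. We also have $\operatorname{rank}(v_1)\le\lambda+g$. If (R1) does not apply, then $r\ge\lambda+m>\lambda+g$, so (R2) applies and is correct.

If $m\le g$, we call the removal *short*. In this case, we first compare all elements of the pool to $v_1$. For this removal only, we increase $\lambda$ by the number of them that are smaller than $v_1$. Then (2) holds, and the argument of Lemma 2.2 applies. Termination also follows as in that lemma.

### 3.2 Counting the Comparisons

**Lemma 3.2.** *Apart from the comparisons in short removals, the algorithm makes at most*

$$\Bigl(1+\frac{h+2}{2g}\Bigr)(n-k)+(h+4)k+O(1)$$

*comparisons.*

*Proof.* We charge the tests of the placements as in Section 2.3. An edge that is cut in (P2) is charged to $p$. An edge that is cut in (R2) is charged to $v_1$. An edge that is deleted in (R1) is charged to $v_m$. When the algorithm stops, every remaining edge either belongs to the last pivot, to which we charge it, or lies in the pool. The edges in the pool and a possible final sort contribute $O(1)$.

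Consider a pivot with final values $|L(v)|=a$ and $|H(v)|=b$. If it is deleted by (R2), then $a+1$ elements smaller than the target are deleted. Since $b\le2a+2$, its charge is at most

$$(2+h)+b+(2+h)a\le(h+4)(a+1).$$

If it is deleted by (R1), then $(b+1)g$ elements larger than the target are deleted. Since $a\le b/2$, its charge is at most

$$(b+1)(g-1)+2+b+(2+h)a\le(b+1)\Bigl(g+\frac{h+2}2\Bigr).$$

The second bound also covers a pivot that is output. In that case, all but one of the $(b+1)g$ elements are larger than the target. Summing over all pivots proves the lemma. ∎

A short removal costs fewer than $g$ comparisons, so it remains to show that short removals are rare.

**Lemma 3.3.** *There are $O(n/\log n)$ short removals.*

*Proof.* The *size* of a pivot is the number $(b+1)g+a$ of elements in its tournament and its bags. It never decreases. By Lemma 2.3, it is at most $3g(a+1)$ and at most $2(b+1)g$. Deleting a pivot of size $\sigma$ therefore deletes at least $\sigma/(3g)$ elements. Hence the final sizes of all deleted pivots add up to at most $3gn$.

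Let $N_i$ be the number of deleted pivots of final size at least $2^i$. Then $\sum_{i\ge0}2^iN_i\le6gn$. Thus, there is an integer $i$ with $0\le i\le\frac12\log n$ and

$$2^iN_i\le \frac{12gn}{\log n}.$$

Call a pivot *large* if its current size is at least $2^i$. The deletions of large pivots divide the run into $N_i+1$ periods.

Consider the first short removal of a period. At this moment, there are at most $g$ pivots, and the pool has fewer than $g$ elements. So fewer than $g(2^i+1)$ live elements lie outside the large pivots, their tournaments, and their bags. Until the period ends, only these elements can be deleted, and every removal deletes at least one of them. Including the removal that ends it, the period therefore has at most $3g\,2^i$ short removals.

The total is at most $3g\,2^i(N_i+1)\in O(n/\log n+\sqrt n)$. ∎

Theorem 3.1 follows from Lemmas 3.2 and 3.3 by substituting $h=\ell-1$ and $2g=2^{\ell}$.

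## 4 Selection Under Additive Noise

Theorem 2.1 bounds the smoothed number of comparisons by $3n$ for every $d$. In this section, we find the optimal leading term for all but the smallest noise levels.

**Theorem 4.1.** *Let $d=d(n)\in\omega(\log n/n)$. There is a deterministic algorithm that, given $d$, selects the $k$-th smallest element with a smoothed number of at most $n+\min(k,n-k)+o(n)$ comparisons. Every algorithm needs at least $n+\min(k,n-k)-o(n)$.*

For the lower bound, take $s=(0,\dots,0)$. Then $\bar s$ is in uniformly random order, and the bound of Cunto and Munro [8] applies. For the upper bound, we extract a few random bits from a short prefix of the input and use them to draw a sample from the rest.

Let $\delta=\min(d,1)$ and $\gamma=\delta n/\log n$, so that $\gamma\to\infty$. Let $R=\lceil\gamma^{1/4}\rceil$, and let $Q$ be the largest power of two that is at most $R$. Let $M$ be the least even integer that is at least $n/(\sqrt\gamma\log n)$. Then

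$$M\log M\in o(n),\qquad M\delta\ge\sqrt\gamma,\qquad M\ge\sqrt{n/\log n}.$$

### 4.1 Random Bits from the Noise

**Lemma 4.2.** *With $o(n)$ comparisons among $\bar s_1,\dots,\bar s_M$, we can compute $t=2\log Q$ bits whose distribution is within total variation distance $o(1)$ of uniform. This holds uniformly in $s$.*

*Proof.* Sort these $M$ elements, and divide the sorted sequence into $M/2$ consecutive pairs. A pair yields the bit 1 if its smaller element has the smaller position in the input, and the bit 0 otherwise. Divide the pairs into $t$ blocks of at least $\lfloor M/(2t)\rfloor$ pairs each, and output the parity of each block.

For the analysis, partition the real line into *cells* of length $d/R$. Call element $i$ *regular* if the cell containing $\bar s_i$ is a subset of $[s_i,s_i+d]$. This has probability at least $1-1/R$. Call a pair *good* if both its elements are regular and lie in the same cell.

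The number of cells that meet $[0,1+d]$ is $O(R/\delta)\subseteq O(M/R)$. This also bounds the number of pairs whose elements lie in different cells. So the expected number of pairs that are not good is $O(M/R)$. By Markov's inequality, every block contains a good pair with probability $1-O(t/R)=1-o(1)$.

Now condition on the sequence of pairs, each viewed as an unordered set of two positions, and on which pairs are good. The joint density of $\bar s_1,\dots,\bar s_M$ is constant on the box $\prod_i[s_i,s_i+d]$. Exchanging the two values of a good pair stays within this box and preserves both the measure and the conditioning. It flips the bit of that pair and no other bit. Therefore, if every block contains a good pair, the $t$ parities are conditionally uniform. ∎

### 4.2 Sampling with Few Bits

*Proof of Theorem 4.1.* Assume $k\le(n+1)/2$. Let $\alpha=k/n$ and $\varepsilon=Q^{-1/3}$. Let $Y$ consist of the $N=Q^2\lfloor(n-M)/Q^2\rfloor$ elements that follow the prefix. Then $n-N\le M+Q^2\in o(\varepsilon n)$.

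Divide $Y$ by position into $Q^2$ groups of equal size, indexed by $\mathbb F_Q^2$, where $\mathbb F_Q$ is the field with $Q$ elements. Read the bits of Lemma 4.2 as a pair $(a,b)\in\mathbb F_Q^2$. The *sample* is the union of the groups $(z,az+b)$ for $z\in\mathbb F_Q$. It has $N/Q$ elements.

Using Theorem 2.1, select the sample elements $p$ and $q$ of ranks $\lceil(\alpha-2\varepsilon)N/Q\rceil$ and $\lceil(\alpha+2\varepsilon)N/Q\rceil$. If $\alpha\le2\varepsilon$, set $p=-\infty$. Compare every input element to $q$ and, if it is smaller, to $p$. If the target lies strictly between $p$ and $q$, apply Theorem 2.1 to the elements in between. Otherwise, apply it to the whole input. The algorithm is always correct and always makes $O(n)$ comparisons.

The pair $(a,b)$ is independent of $Y$. Fix $Y$, and suppose first that $(a,b)$ is exactly uniform. Then the values $az+b$ are uniform and pairwise independent. For a fixed threshold $y$, the fraction of sample elements that are at most $y$ is thus an average of $Q$ pairwise independent variables in $[0,1]$. Its mean is the corresponding fraction of $Y$, and its variance is at most $1/(4Q)$. By Chebyshev's inequality, it deviates from its mean by more than $\varepsilon/2$ with probability at most $\varepsilon$.

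Let $y_\beta$ be the element of rank $\lceil\beta N\rceil$ in $Y$, with $y_\beta=-\infty$ for $\beta\le0$. We apply the estimate to $\beta=\alpha\pm\varepsilon$ and $\beta=\alpha\pm3\varepsilon$. For large $n$, it shows that

$$y_{\alpha-3\varepsilon}\le p\le y_{\alpha-\varepsilon} \qquad\text{and}\qquad y_{\alpha+\varepsilon}\le q\le y_{\alpha+3\varepsilon}$$

hold with probability at least $1-4\varepsilon$. By Lemma 4.2, they hold with probability $1-o(1)$ for the actual distribution of $(a,b)$.

Ranks in $Y$ and in the whole input differ by at most $n-N\in o(\varepsilon n)$. So on this event, the target lies strictly between $p$ and $q$. Moreover, at most $k+O(\varepsilon n)$ elements are smaller than $q$, and $O(\varepsilon n)$ elements lie between $p$ and $q$. The algorithm then makes $n+k+o(n)$ comparisons. The complementary event contributes $o(1)\cdot O(n)$ to the expectation. ∎

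## 5 Concluding Remarks

Allowing the pivot to move makes Hoare's find linear in the worst case. The resulting bounds are better than all previous ones that we know of, except for ranks within about three percent of the median. Under additive noise, a magnitude of $\omega(\log n/n)$ already lets a deterministic algorithm reach the average-case optimum.

The main open problem is to improve the constant of Dor and Zwick for the median. The algorithm of Section 2 forgets everything about the elements that it returns to the pool. The algorithms of [10, 17], in contrast, owe part of their efficiency to reusing relations among such elements. We do not know how to combine the two savings.

Two further questions remain. One is whether the algorithm can be implemented in place with the same number of comparisons. The other is the smoothed complexity of selection for $d$ between $1/n$ and $\log n/n$.
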